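# The Floer homology of a singularity link is the homology of its Brill–Noether variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tilde X$ be a good resolution of a normal surface singularity whose link is a rational homology sphere. We prove that, for every analytic structure, the variety of pairs $(\mathcal L,\xi)$, with $\mathcal L$ in a suitable component of $\operatorname{Pic}\tilde X$ and $\xi\in H^1(\tilde X,\mathcal L)^*$, has equivariant Borel–Moore homology equal to the lattice homology of the link. Modulo 2 this is $HF^-$. The lattice grading is recovered from Deligne's weight filtration. As a consequence, the normalized Seiberg–Witten invariant is always the Euler integral of $h^1$ over the Picard variety. This is a form of the Seiberg–Witten invariant conjecture that holds with no analytic hypothesis.

## 1. Introduction

### Setting

Let $(X,o)$ be a complex normal surface singularity whose link $\Sigma$ is a rational homology sphere. Fix a good resolution $\tilde X$. Its exceptional curve $E=\sum_{v\in\mathcal V}E_v$ is a tree of smooth rational curves, with dual graph $\Gamma$.

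Let $L=\bigoplus\mathbb ZE_v$, let $L'\supset L$ be the dual lattice, and let $K\in L'$ be the canonical class. Put $p_g=h^1(\mathcal O_{\tilde X})$ and $E_J=\sum_{v\in J}E_v$. For $h\in L'/L$, let $r_h$ be the representative with coefficients in $[0,1)$.

The topological Poincaré series and its counting function are
$$\sum_{l'}z(l')\mathbf t^{l'}=\prod_v(1-\mathbf t^{E_v^*})^{\delta_v-2},\qquad Q(x)=\sum_{l'\in x+L,\ l'\not\ge x}z(l').$$
Here $\delta_v$ is the valency and $\{-E_v^*\}$ is the basis dual to $\{E_v\}$. For $x\in L'$ put
$$w(x)=-\frac{(K+2x)^2+|\mathcal V|}{8},\qquad \mathfrak{sw}_x=\mathfrak{sw}_{[-x]*\sigma_{can}}(\Sigma),$$
with the sign convention of [N2, LS] for Seiberg–Witten invariants.

For $r\in L'$ let $\chi_r(l)=-\frac12(l,l+K+2r)$. Let $S_n\subset L\otimes\mathbb R$ be the union of the lattice cubes on whose vertices $\chi_r\le n$. Némethi's *lattice homology* [N1] is $\bigoplus_{q,n}H_q(S_n)$, with $U$ acting by the inclusions $S_n\subset S_{n+1}$.

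### What was known

Némethi [N2] proved that $Q(x)=w(x)-\mathfrak{sw}_x$ for $x$ deep in the Lipman cone $\sum\mathbb R_{\ge0}E_v^*$. László and Szilágyi [LS] studied this quasipolynomial behaviour, and built a polynomial whose value at $1$ is $w(r_h)-\mathfrak{sw}_{r_h}$. Zemke [Ze, Theorem 1.1] proved that lattice homology over $\mathbb F_2$ is $HF^-(\Sigma)$.

The problem behind this theory is to say what these invariants mean for the analytic germ. The Seiberg–Witten invariant conjecture of Némethi and Nicolaescu [NN] extends the Casson invariant conjecture of Neumann and Wahl [NW]. For $\mathbb Q$-Gorenstein germs it predicted
$$p_g=w(0)-\mathfrak{sw}_0.\tag{1}$$
This is known for weighted homogeneous germs and for $z^n=f(x,y)$ with $f$ irreducible [NN], for splice quotients [NO], and for Newton nondegenerate hypersurfaces [S]. It is false in general, even for hypersurfaces [LMN].

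Algebro-geometric descriptions of the Floer theory were known for Seifert spaces [MOY], and for almost rational graphs with an extremal analytic structure [DSS]. The analytic lattice cohomology of [AN] categorifies $p_g$, but it changes with the analytic structure.

### Results

Let $P_r$ be the space of line bundles on $\tilde X$ of degree $-(r,E_v)$ on each $E_v$. It is an affine space of dimension $p_g$. The **Brill–Noether variety** is
$$W_r=\{(\mathcal L,\xi):\ \mathcal L\in P_r,\ \xi\in H^1(\tilde X,\mathcal L)^*\}.$$
It is an affine variety (see §3), and $T=\mathbb C^*$ acts on it by scaling $\xi$. Its equivariant Borel–Moore homology $H^T_*(W_r)$ is a module over $H^*(BT)=\mathbb Z[U]$.

**Theorem A.** *Let $r=r_h$. For every analytic structure the following hold.*

*(a) With any coefficient ring, there are isomorphisms commuting with $U$,*
$$H^T_i(W_r)\cong\bigoplus_{q-2n=i-2p_g}H_q(S_n).$$

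*(b) The mixed Hodge structure on $H_*^T(W_r;\mathbb Q)$ has only even weights, and*
$$\operatorname{Gr}_{-2j}H^T_{2j+q}(W_r;\mathbb Q)\cong H_q(S_{p_g-j};\mathbb Q).$$

Weights are normalized so that the class of an invariant subvariety of dimension $j$ has weight $-2j$. By Zemke's theorem, (a) gives an isomorphism of relatively graded $\mathbb F_2[U]$-modules
$$HF^-(\Sigma,\mathfrak s_h)\cong H^T_*(W_{r_h};\mathbb F_2),$$
where $\mathfrak s_h$ is the corresponding spin$^c$ structure. Zemke [Ze] asks for a more intrinsic interpretation of the lattice grading $q$. For singularity links, (b) gives one: $q$ is degree plus weight.

For example, take $x^2+y^3+z^7=0$. Then $P_0=\mathbb C$, and $h^1$ vanishes except at $\mathcal O$, where it is $1$. So $W_0$ is two crossing lines, and $H^T_*(W_0)=\mathbb Z[U]\oplus\mathbb Z$.

Write $e$ for the Euler characteristic with compact supports, and put
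$$\int_P h^1\,de=\sum_{k\ge1}e\{\mathcal L\in P:h^1(\mathcal L)\ge k\}.$$

**Theorem B.** *For every analytic structure and every $x\in L'$,*
$$Q(x)+\int_{P_x}h^1\,de=w(x)-\mathfrak{sw}_x .$$
*In particular,*
$$w(0)-\mathfrak{sw}_0=p_g+\int_{P_0\setminus\{\mathcal O\}}h^1\,de.\tag{2}$$

The first formula gives the exact difference between the counting function and its quasipolynomial. Since $Q(r_h)=0$, it also identifies the value at $1$ of the László–Szilágyi polynomial as an Euler integral.

Formula (2) gives the exact obstruction to (1). The Casson invariant conjecture becomes the statement that the integral in (2) vanishes for complete intersections with integral homology sphere link. We do not settle that conjecture. We do obtain (1) for a further class.

**Theorem C.** *Let $\tau$ be an automorphism of $(X,o)$ of finite order that lifts to $\tilde X$, and suppose $X/\tau$ is rational or smooth. Let $\Lambda_n$ be the Lefschetz number of $\tau$ on $S_n$, for $r=0$. Then*
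$$p_g=\sum_{n<0}\Lambda_n+\sum_{n\ge0}(\Lambda_n-1).$$
*If $\tau$ fixes every vertex of $\Gamma$ of valency at least $3$, then (1) holds.*

This applies to $z^n=f(x,y)$ with $f$ reducible. It also goes beyond splice quotients: the example $z^2=(y+x^2)(y^3+x^{11})$ of [LMN] meets all the hypotheses and is not a splice quotient.

**Sources of ideas.** Brill–Noether theory on resolutions is due to Nagy and Némethi [NaN], who also relate spaces of divisors to the series above. Replacing a zero set by a set $\{\operatorname{Re}f\le0\}$ is dimensional reduction, and §6 uses the associated exponential Hodge structures [KS]. Lemma 3(i) is implicit in [N2]. The space $\mathcal H$ in §6 is the lattice space of [DSS].

## 2. Preliminaries

### Topology

All spaces are locally compact and semialgebraic. Call a space *null* if $H^*_c(-;\mathbb Z)=0$. The following are null:

- a product with a closed half-line;
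- a space that admits a map with null fibres;
- a space with a finite closed filtration whose strata are null.

An *equivalence* is a proper $S^1$-equivariant map inducing an isomorphism on $H_c^*(-;\mathbb Z)$. Equivariant closed inclusions with null complement are equivalences. So are proper equivariant maps with contractible fibres.

Put $Y_\nu=(Y\times S^{2\nu+1})/S^1$. By definition $H^T_i(Y)=H^{BM}_{i+2\nu}(Y_\nu)$ for $\nu\gg0$. The Leray spectral sequence over $\mathbb P^\nu$ shows that equivalences induce isomorphisms on $H_*^T$, with any coefficients.

A *cone* over a compact contractible space $Y_0$ is a closed subset $Y\subset Y_0\times\mathbb C^k$ that contains $Y_0\times0$ and is stable under scalars. Put $\mathbb PY=(Y\setminus Y_0)/T$. A *morphism* of cones is a continuous $T$-equivariant map under which the preimage of the zero section is the zero section. It need not be linear, and it is automatically proper. A cone has *rank* $d$ if $H_c^*(Y)$ is $\mathbb Z$, placed in degree $2d$.

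**Lemma 1.** *If $Y$ has rank $d$, then $H^*(\mathbb PY)=\mathbb Z[U]/U^d$. Every morphism between cones of equal rank is an equivalence.*

*Proof.* The space $Y\setminus Y_0$ is a cohomology $(2d-1)$-sphere, and is empty if $d=0$. Since $\mathbb PY$ is finite-dimensional, the Gysin sequence gives the first claim. A morphism preserves $U$, so it induces an isomorphism on $H^*(\mathbb PY)$. The Gysin sequence and the five lemma finish the proof. ∎

### The lattice

Fix $r\in L'$. Fix $Z\in L$ with $Z\ge E$ and
$$(Z+K,E_v)\le0,\qquad (Z+K+r,E_v)\le0\qquad\text{for all }v.\tag{3}$$
Let $R$ be the real box $[0,Z]$. Adjunction gives
$$k_v(l):=\chi_r(l-E_v)-\chi_r(l)=(K+r+l,E_v)+1.$$
This is nondecreasing in the coordinates of $l$ other than $l_v$.

**Lemma 2.** *If $r=r_h$ and $a\in L$, $a\le0$, then $S_n\cap[a,Z]\subset S_n$ is a homotopy equivalence.*

*Proof.* Since $S_n$ is compact, it suffices to deformation retract $S_n\cap[a,b]$ onto $S_n\cap R$ whenever $a\le0$ and $b\ge Z$.

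If $b\ne Z$, negative definiteness gives $v$ in the support of $b-Z$ with $(b-Z,E_v)<0$. Then $k_v\le0$ on the face $l_v=b_v$, so that face can be pushed down one step.

If $a\neq0$, write $r+a=r'-x$, where $x>0$ has the same support as $a$ and $r'\ge0$ has disjoint support. Then $(r+a,x)>0$. So some $v$ in the support of $a$ has $k_v(a+E_v)=(r+a,E_v)-1\ge0$. The face $l_v=a_v$ can therefore be pushed up one step. Repeat these two moves. ∎

A *cube* is $\square=[a,b]\subset R$ with $a\in L$ and $b=a+E_J$. We call $J$ its set of directions. For $\theta\in R$, let $[\theta]$ be the cube spanned by the lattice points nearest to $\theta$. Its directions are the half-integral coordinates of $\theta$. Maxima and minima over a cube are taken over its vertices. Put
$$S_n^*=\{\theta\in R:\min\nolimits_{[\theta]}\chi_r\le n\}.$$

**Lemma 3.** *Let $\square$ be a cube with directions $J$.*

*(i) If $J\neq\emptyset$, there is $v\in J$ such that $\chi_r$ is monotone on $\square$ in direction $v$, in the same sense on all parallel edges.*

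*(ii) If $J$ is connected in $\Gamma$, then $|J|\le 2(\max_\square\chi_r-\min_\square\chi_r)+1$.*

*(iii) The sets $S_n\cap\square$ and $S_n^*\cap\square$ are contractible if $\min_\square\chi_r\le n$, and empty otherwise.*

*Proof.* (i) Take $v$ with at most one neighbour in $J$. The increments in direction $v$ then take at most two values, which are consecutive integers.

(ii) Let $J=J_0\sqcup J_1$ be the bipartition of the tree $J$. Then
$$\chi_r(a+E_{J_0})+\chi_r(a+E_{J_1})-\chi_r(a)-\chi_r(b)=(E_{J_0},E_{J_1})=|J|-1.$$

(iii) Push onto a facet along the direction given by (i), and induct. ∎

By Mayer–Vietoris, $S_n\cap R\subset S_n^*$ is a homology isomorphism.

## 3. Equations for $W_r$

By (3) and Grauert–Riemenschneider vanishing, $P_r$ and the groups $H^1(\mathcal L)$ can be computed on the projective scheme $Z$. Let $\mathcal J$ be its nilradical. Since $E$ is a tree of rational curves, $H^1(\mathcal J)=H^1(\mathcal O_Z)$.

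For an affine space $S$, the exponential of $\mathcal J$ classifies line bundles of multidegree zero on $Z\times S$ by $H^1(\mathcal J)\otimes\mathcal O(S)$. So there is a Poincaré bundle $\mathcal P$ on $Z\times P_r$, universal for families over affine spaces. We set
$$W_r=\operatorname{Spec}\operatorname{Sym}R^1\mathrm{pr}_*\mathcal P.$$
Since $R^1$ commutes with base change, its points are as described in §1.

Let $\kappa$ be the maximum of $|k_v(l)|$ over all $v$ and all $l\in L\cap R$. Choose $\beta>2\kappa$, and mark $\beta$ points $p$ on each $E_v$, away from the nodes of $E$. At each marked point take coordinates $(u,t)$ with $E=\{t=0\}$. Let $D$ be the sum of the discs $\{u=0\}$.

For $1\le i<Z_v$, let $\mathcal I_{v,i}\subset\mathcal J$ be the sheaf of sections that are supported on $E_v$ and vanish to order at least $i$ along it. This sheaf is filtered by line bundles on $E_v$ that do not depend on $D$. We may therefore take $\beta$ so large that $H^1(\mathcal I_{v,i}(D))=0$ for all $v,i$.

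Put
$$G=\bigoplus_v\bigoplus_{p\in E_v}t\,\mathbb C[t]/t^{Z_v}\mathbb C[t].$$
For $g\in G$, let $D_g$ be the divisor on $Z$ with local equations $u=g_p(t)$. Fix $\mathcal L_0\in P_r$ and set $\mathcal L_g=\mathcal L_0(D_g-D)$.

**Lemma 4.** *The map $c:G\to P_r$, $g\mapsto\mathcal L_g$, is isomorphic to a projection $P_r\times\mathbb C^m\to P_r$.*

*Proof.* Let $\partial$ send a principal part with coefficients in $\mathcal J$ to its class in $H^1(\mathcal J)$. The divisor $D_g-D$ has local equations $1-g_p/u$. So, with origin $\mathcal L_0$ and up to sign,
$$c(g)=\partial\sum_p\sum_{k\ge1}\frac{g_p^k}{k\,u^k}.$$
Let $\lambda(g)=\partial\sum_p g_p/u$ be the linear part. Let $G_i\subset G$ consist of the elements divisible by $t^i$.

Since $H^1(\mathcal I_{v,i}(D))=0$, the image of $H^1(\mathcal I_{v,i})$ lies in $\lambda(G_i)$. The map $\bigoplus_v\mathcal I_{v,1}\to\mathcal J$ has cokernel of finite length, so $\lambda$ is surjective. Moreover, at each $p$ we can write $\partial(t^i/u^k)=\lambda(\epsilon_{p,i,k})$ with $\epsilon_{p,i,k}\in G_i$.

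Thus $c=\lambda\circ\alpha$, where
$$\alpha(g)=g+\sum_{p,i}\sum_{k\ge2}\tfrac1k\,(\text{coefficient of }t^i\text{ in }g_p^k)\,\epsilon_{p,i,k}.$$
For $k\ge2$ that coefficient involves only terms of $g_p$ of degree less than $i$. So $\alpha$ is a unitriangular polynomial automorphism. ∎

Put $\mathcal K=\omega_{\tilde X}\otimes\mathcal L_0^{-1}$ and $\mathcal F=\mathcal K(D)$. Trivialize $\mathcal F$ near the marked points. For $0\le l\le Z$ let
$$A_l=H^0(\mathcal F(l)/\mathcal F)\subset A:=A_Z .$$
For $x\in A$, let $b(x)\in L$ record its pole orders along the curves $E_v$. Then $x\in A_l$ if and only if $b(x)\le l$.

The degree of $\mathcal F(l)$ on $E_v$ is $\beta+k_v(l)-1\ge\kappa$. Hence $H^1(\mathcal F(l)/\mathcal F(l'))=0$ for $0\le l'\le l\le Z$, and
$$A_l/A_{l-E_v}=H^0(E_v,\mathcal F(l)),\qquad \dim A_l=\beta\sum_vl_v-\chi_r(l).$$

Let $B=\bigoplus_v\bigoplus_{p\in E_v}t^{-Z_v}\mathbb C[[t]]/\mathbb C[[t]]$, and put $\gamma=\dim B$. Define
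$$\Phi_g:A\to B,\qquad \Phi_gx=\big(x_p(g_p(t),t)\big)_p,$$
where $x_p(u,t)$ is the local expansion of $x$. This map is restriction to $D_g$. So, in families, it computes the cohomology of $\mathcal F(Z)|_Z(-D_g)=\omega_Z\otimes\mathcal L_g^{-1}$. Serre duality and Lemma 4 give
$$\tilde W:=\{(g,x):\Phi_gx=0\}\cong W_r\times_{P_r}G\cong W_r\times\mathbb C^m.\tag{4}$$

We will need a splitting of $A$. Choose a complement $A_{v,j}$ to $A_{(j-1)E_v}$ in $A_{jE_v}$. For an edge $vv'$, the dimension formula shows that
$$A_{(j-1)E_v+j'E_{v'}}+A_{jE_v+(j'-1)E_{v'}}$$
has codimension one in $A_{jE_v+j'E_{v'}}$. Choose a complementary line $A_{v,j;v',j'}$. Then
$$A_l=\bigoplus_{v}\bigoplus_{1\le j\le l_v}A_{v,j}\ \oplus\ \bigoplus_{vv'}\ \bigoplus_{1\le j\le l_v,\ 1\le j'\le l_{v'}}A_{v,j;v',j'}.\tag{5}$$

To see this, take leading terms along $E_v$. The space $A_{v,j}$ gives all of $H^0(E_v,\mathcal F(jE_v))$. The line $A_{v,j;v',j'}$ gives a section whose only pole is at $E_v\cap E_{v'}$, of order exactly $j'$. So the summands with $j=l_v$ span $A_l/A_{l-E_v}$. By induction the summands in (5) span $A_l$, and the dimensions agree.

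## 4. Removing the analytic structure

For $y\in B^*$, let $y_{p,j}$ be the coordinate dual to $t^{-j}$ at $p$. Write $y_{v,j}=(y_{p,j})_{p\in E_v}\in B^*_{v,j}$. Define $a(y)\in L\cap R$ by letting $a_v(y)$ be the largest $j$ with $y_{v,1}=\dots=y_{v,j}=0$. Put $B^a=\{y:a(y)\ge a\}$.

Let $T$ act on $A\times B^*$ by $(\lambda x,\bar\lambda y)$. This is scalar multiplication if $B^*$ is given the conjugate complex structure. Put
$$f(g,x,y)=y(\Phi_gx),\qquad M=\{\operatorname{Re}f\le0\}\subset G\times A\times B^* .$$

Let $\square=[a,b]$ be a cube with directions $J$. For $v\in J$ and $x\in A_b$, let $\phi_{v,b_v}(x)\in\mathbb C^\beta$ list the values, at the marked points of $E_v$, of the coefficient of $t^{-b_v}$. On $G\times A_b\times B^a$ we have
$$f=\sum_{v\in J}y_{v,b_v}(\phi_{v,b_v}x),\tag{6}$$
which does not depend on $g$. Define
$$N_\square=\{(x,y)\in A_b\times B^a:\ \operatorname{Re}\,y_{v,b_v}(\phi_{v,b_v}x)\le0\ \text{ for all }v\in J\},\qquad N=\bigcup_\square N_\square .$$
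If $\square'$ is a face of $\square$, then $N_{\square'}\subset N_\square$. Finally, let $M'\subset M$ be the closed subset where $b(x)\le a(y)+E$.

**Proposition 5.** *The inclusions $\tilde W\times B^*\subset M$ and $G\times N\subset M'\subset M$ are equivalences.*

*Proof.* The nonempty fibres of $M\setminus(\tilde W\times B^*)$ over $(g,x)$ are closed half-spaces. This proves the first claim.

Next fix $(g,x)$ and put $b=b(x)$. The fibres of $M'$ and $G\times N$ lie in the vector space $\{y:a(y)\ge b-E\}$. They are cut out there by $\sum_v q_v\le0$ and by $q_v\le0$ for all $v$, respectively. Here $q_v=\operatorname{Re}\,y_{v,b_v}(\phi_{v,b_v}x)$, and $v$ runs over the support of $b$. If all the forms $q_v$ vanish, the two fibres coincide. Otherwise both are null. So $G\times N\subset M'$ is an equivalence.

It remains to show that $M\setminus M'$ is null. Stratify it by $b=b(x)$. On one stratum, fix

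- the leading terms $0\neq s_v\in H^0(E_v,\mathcal F(b))$ of $x$, for all $v$ with $b_v>0$;
- the coordinates $y_{v,j}$ with $j<b_v$, which are not all zero.

The remaining variables form an affine space. It suffices to find a direction in it along which $f$ has constant nonzero derivative. The fibre $\{\operatorname{Re}f\le0\}$ is then a product with a closed half-line.

Choose $v$ such that $y_{v,j}\ne0$ for some $j<b_v$. There are three cases.

*Case 1: $s_v(p)\neq0$ at some marked point $p\in E_v$.* Vary $y_{p,b_v}$. The derivative is $s_v(p)$.

In the other cases $s_v$ vanishes at all $\beta$ marked points. Its degree is less than $\beta+\kappa$, so at most $\kappa$ of them are multiple zeros.

*Case 2: $y_{p,j}\ne0$ for some simple zero $p$ and some $j<b_v$.* Take $j$ minimal for this $p$, and vary the coefficient of $t^{b_v-j}$ in $g_p$. The derivative of $x_p(g_p(t),t)$ is
$$t^{b_v-j}\,\partial_ux_p(g_p(t),t)=s_v'(p)\,t^{-j}+O(t^{-j+1}).$$
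By minimality of $j$, the derivative of $f$ is $y_{p,j}\,s_v'(p)\neq0$.

*Case 3: neither of the above.* Take $j$ minimal with $y_{v,j}\ne0$. This vector is supported on at most $\kappa$ points. Since $\mathcal F(jE_v)$ has degree at least $\kappa$ on $E_v$, there is $x'\in A_{jE_v}$ with $y_{v,j}(\phi_{v,j}x')\neq0$. Vary $x$ in the direction $x'$. The leading terms are unchanged because $j<b_v$. The derivative of $f$ is $y_{v,j}(\phi_{v,j}x')$. ∎

## 5. Comparison with the lattice

Put
$$d(l)=\dim(A_l\times B^l)=\gamma-\chi_r(l),\qquad d(\square)=\max\nolimits_\square d.$$

**Lemma 6.** *The cone $N_\square$ has rank $d(\square)$.*

*Proof.* Let $V_\square\subset N_\square$ be the linear subspace where $\phi_{v,b_v}x=0$ for all $v\in J$. Its complement has null fibres over $x$. So $N_\square$ has rank
$$\dim V_\square=d(a)+h^0(\mathcal K(b)/\mathcal K(a)).$$
Choose $v$ as in Lemma 3(i). Recall that $\mathcal K(l)$ has degree $k_v(l)-1$ on $E_v$, and that $k_v(l)=d(l)-d(l-E_v)$.

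If $d$ is nonincreasing in direction $v$, then $\mathcal K(b)|_{E_v}$ has no sections. The displayed number is then unchanged when $b$ is replaced by $b-E_v$.

If $d$ is nondecreasing in direction $v$, then $\mathcal K(a+E_v)|_{E_v}$ has $h^1=0$ and $h^0=d(a+E_v)-d(a)$. The number is then unchanged when $a$ is replaced by $a+E_v$.

In both cases $d(\square)$ is also unchanged. Induct on $|J|$. ∎

Define a cone over $R$ by
$$\mathcal N=\{(\theta,x,y):(x,y)\in N_{[\theta]}\}.$$
The fibre of $\mathcal N\to N$ over $(x,y)$ is the nonempty box
$$\{\theta\in R:\ b_v(x)-\tfrac12\le\theta_v\le a_v(y)+\tfrac12\ \text{ for all }v\}.\tag{7}$$
So $\mathcal N\to N$ is an equivalence. For the same reason, so is $\mathcal N|_\square\to N_\square$.

**Lemma 7.** *Over the interior of a cube $\square$ with directions $J$, the compactly supported cohomology of $\mathcal N$ is concentrated in degree $|J|+2\min_\square d$. If $J$ is connected or empty, this degree is at most $2d(\square)+1$.*

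*Proof.* The case $J=\emptyset$ is clear. Otherwise write $\square=\square'\times[j-1,j]$, with $d$ monotone in the last direction, say nondecreasing.

For $\theta'$ in the interior of $\square'$, the inclusion $N_{[\theta']\times\{j\}}\subset N_{[\theta']\times[j-1,j]}$ is an equivalence by Lemmas 1 and 6. Hence the part of $\mathcal N$ over $\{\theta'\}\times[j-\frac12,j)$ is null. What remains is the product of $(j-1,j-\frac12)$ with the part of $\mathcal N$ over the open face $\square'\times\{j-1\}$. The first claim follows by induction. The second is Lemma 3(ii). ∎

We now identify all the cones $N_\square$ with standard vector spaces at once. Lemma 7 removes the obstruction to doing this when $J$ is connected. The tree structure reduces the general case to that one.

**Proposition 8.** *There is a map $F:\mathcal N\to\mathbb C^\infty$ that restricts to a morphism of cones $\mathcal N|_\square\to\mathbb C^{d(\square)}$ for every cube $\square$.*

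*Proof.* **Blocks.** View $\Gamma$ as a topological tree and choose a root vertex. Say that the summands $A_{v,j}$ and $B^*_{v,j}$ are located at $v$, and that $A_{v,j;v',j'}$ is located on the open edge $vv'$.

Let $\square$ be a cube with directions $J$. Its *blocks* are the vertices $v\notin J$, together with the connected components of their complement in $\Gamma$. We record a block $C$ together with the projection $\square_C$ of $\square$ to the coordinates $v\in\bar C$. The direction set $J_C=J\cap C$ of $\square_C$ is connected or empty.

The inequality attached to $v\in J$ involves only summands located at $v$ and on the edges at $v$. With (5), this gives
$$\mathcal N|_\square=\prod_C\mathcal N_C .$$
Here $\mathcal N_C$ is a cone over $\square_C$ that involves only the summands located in $C$ and depends only on $(C,\square_C)$.

Let $d_C$ be the largest dimension of a fibre of $\mathcal N_C$ over a vertex of $\square_C$. Then $d(\square)=\sum_Cd_C$. Also $d_C\ge|J_C|$, because the fibre over the lowest vertex contains $B^*_{v,b_v}$ for each $v\in J_C$.

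Every block $C$ occurs in a cube whose direction set is exactly $J_C$. For that cube the other factors are vector spaces. So Lemma 7 gives
$$H_c^k(\mathcal N_C|_{\operatorname{int}\square_C})=0\quad\text{for }k>2d_C+1.\tag{8}$$

**Maps attached to blocks.** The blocks of a cube form a rooted tree. The children of $C$ correspond to the ways of leaving $C$ away from the root, so they are indexed by a set depending only on $C$. Let $s$ be their number. We construct continuous $T$-equivariant maps
$$F_C:\mathcal N_C\times(\mathbb C^\infty)^s\to\mathbb C^\infty$$
with two properties.

1. For all $n_1,\dots,n_s\ge0$, the map $F_C$ restricts to a morphism of cones $\mathcal N_C\times\prod_i\mathbb C^{n_i}\to\mathbb C^{d_C+\sum n_i}$.
2. Over a proper face of $\square_C$, the block $C$ breaks into smaller blocks. There $F_C$ is the composite of their maps along the tree, each output being fed to the parent block.

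We induct on $|J_C|$. Property 2 prescribes $F_C$ over $\partial\square_C$. The prescriptions agree where faces meet, by property 2 for smaller blocks. They satisfy property 1, because the numbers $d_{C'}$ of the smaller blocks sum to at most $d_C$.

Now extend by a second induction, on $(n_i)$. Put $Y=\mathcal N_C\times\prod\mathbb C^{n_i}$ and $\mu=d_C+\sum n_i$. Let $Y'\subset Y$ be the union of the part over $\partial\square_C$ and the parts where some $n_i$ is lowered. The map is already defined on $Y'$, with values in $\mathbb C^\mu$. Its complement is
$$Y\setminus Y'=\mathcal N_C|_{\operatorname{int}\square_C}\times\prod_i(\mathbb C^{n_i}\setminus\mathbb C^{n_i-1}),$$
where $\mathbb C^{-1}=\emptyset$.

By (8), this space has $H_c^k=0$ for $k>2\mu+1$. The same holds after the zero section is removed, since $|J_C|\le\mu$. What is left is a $\mathbb C^*$-bundle over $\mathbb PY\setminus\mathbb PY'$. Its top nonvanishing degree exceeds that of its base by $2$. Therefore
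$$H^k(\mathbb PY,\mathbb PY';\mathbb Z)=0\quad\text{for }k\ge2\mu,$$
and by universal coefficients the same holds for any coefficient group.

A morphism $Y\to\mathbb C^\mu$ is the same as a section of the associated bundle over $\mathbb PY$ with fibre $\mathbb C^\mu\setminus0$. The structure group $T$ is connected. So the obstructions to extending the section from $\mathbb PY'$ lie in the untwisted groups
$$H^k(\mathbb PY,\mathbb PY';\pi_{k-1}S^{2\mu-1}).$$
These vanish for $k<2\mu$ by connectivity of the sphere, and for $k\ge2\mu$ by the above. If $\mu=0$, then $\mathbb PY$ is empty. This constructs $F_C$.

Finally, define $F$ over $\square$ by composing the maps of all its blocks along the tree. By property 2 these definitions agree on common faces. By property 1 they are morphisms to $\mathbb C^{d(\square)}$. ∎

## 6. Proof of Theorem A

Consider the two cones over $R$
$$\mathcal H=\bigcup_\square\square\times\mathbb C^{\min_\square d}\quad\subset\quad\mathcal H^*=\{(\theta,\zeta):\zeta\in\mathbb C^{d([\theta])}\}.$$
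Over a cube $\square$, both project onto $\mathbb C^{d(\square)}$ with contractible fibres, by Lemma 3(iii). So both have rank $d(\square)$ there.

Define $\psi,\rho:R\to R$ coordinatewise. They fix the integers and are piecewise linear on each interval $[j,j+1]$. The map $\psi$ collapses each outer quarter to the nearest endpoint and is linear in between. The map $\rho$ collapses the middle half to the midpoint and is linear on the outer quarters.

Then $[\psi\theta]=[\theta]$ and $\psi\theta\in[\rho\theta]$. Hence
$$(\theta,x,y)\mapsto(\rho\theta,F(\psi\theta,x,y))$$
is a morphism $\mathcal N\to\mathcal H^*$ that preserves the part over each closed cube. By Lemma 1, this morphism and the inclusion $\mathcal H\subset\mathcal H^*$ are equivalences over each closed cube. By Mayer–Vietoris they are equivalences.

For every $r\in L'$ we have now obtained a chain of equivalences
$$W_r\times\mathbb C^m\times B^*\ \to\ M\ \leftarrow\ G\times\mathcal N\ \to\ G\times\mathcal H^*\ \leftarrow\ G\times\mathcal H.\tag{9}$$

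**Part (a).** Since $\dim G=p_g+m$, the Thom isomorphism gives
$$H^T_i(W_r)\cong H^T_{i+2\gamma-2p_g}(\mathcal H).$$
The space $\mathcal H_\nu$ is the complement of $\mathbb P\mathcal H$ in the compact space
$$\bigcup_n\,(S_n\cap R)\times\mathbb P^{\nu+\gamma-n}.$$
For $\nu\gg0$, removing $\mathbb P\mathcal H$ does not affect the degrees that compute $H_i^T$.

Give the compact space its product cell structure. Its cellular chain complex is the direct sum of the complexes $C_*(S_n\cap R)$, shifted up by $2(\nu+\gamma-n)$. Cap product with the hyperplane class sends $\sigma\times[\mathbb P^k]$ to $\sigma\times[\mathbb P^{k-1}]$, so it acts by the inclusions $S_n\subset S_{n+1}$.

Thus $H_q(S_n\cap R)$ appears in $H^T_*(W_r)$ in degree $2p_g+q-2n$. Lemma 2 completes the proof of (a).

**Part (b).** Let $Y=G\times A\times B^*$. The algebraic action $(\lambda x,\lambda^{-1}y)$ agrees with ours on $S^1$. It makes $Y_\nu$ an algebraic variety on which $f$ is a regular function. Extend $f$ to a proper map $\bar f:\bar Y\to\mathbb C$, and put $\Delta=(\bar Y\setminus Y_\nu)\cup\bar f^{-1}(-1)$.

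Let $Y'\subset Y$ be a closed subvariety that is stable under scaling $x$ and $y$ separately. Then $\mathcal G=Rf_!\mathbb Q_{Y'_\nu}$ is locally constant on $\mathbb C^*$. So both $H_c^*(\{\operatorname{Re}\le0\};\mathcal G)$ and $H^*(\mathbb C,\{-1\};\mathcal G)$ are naturally isomorphic to $H^*([-1,0],\{-1\};\mathcal G)$. In other words,
$$\mathsf H^*(Y'):=H_c^*((Y'\cap M)_\nu;\mathbb Q)\cong H^*(Y'_\nu\cup\Delta,\Delta;\mathbb Q).$$
The right side is the cohomology of an algebraic pair. This gives $\mathsf H^*(Y')$ a mixed Hodge structure, natural in $Y'$. If $f$ vanishes on $Y'$, it is the usual one on $H_c^*(Y'_\nu)$.

Put $Y_\square=G\times A_b\times B^a$. Then $M\cap\bigcup Y_\square=M'$. By Proposition 5, restriction gives isomorphisms of mixed Hodge structures
$$\mathsf H^*(\tilde W\times B^*)\cong\mathsf H^*(Y)\cong\mathsf H^*\big(\textstyle\bigcup_\square Y_\square\big).$$
By (6), the inclusions $G\times V_\square\subset G\times N_\square\subset Y_\square\cap M$ are equivalences. The space $(G\times V_\square)_\nu$ is a vector bundle over $\mathbb P^\nu$ on which $f=0$. So $\mathsf H^i(Y_\square)$ is pure of weight $i$, and vanishes for odd $i$.

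The order complex of an upward closed family of cubes is the set of $\theta$ for which $[\theta]$ belongs to the family. For the family of cubes whose $Y_\square$ contains a given point, this set is the box (7), which is contractible. Cohomological descent therefore gives a spectral sequence of mixed Hodge structures [De, §8.3]
$$E_1^{q,i}=\bigoplus_{\square_0\subsetneq\dots\subsetneq\square_q}\mathsf H^i(Y_{\square_0})\ \Longrightarrow\ \mathsf H^{q+i}\big(\textstyle\bigcup_\square Y_\square\big).$$
By purity it degenerates at $E_2$, and $E_2^{q,i}$ is the graded piece of weight $i$.

Dualize, and take $i=2(\nu+\dim G+\gamma-n)$ with $\nu\gg0$. By Proposition 8 and Lemma 1, the coefficient system is $\square\mapsto H^T_{2(\gamma-n)}(\mathbb C^{d(\square)};\mathbb Q)$. This is the constant system $\mathbb Q$ on the cubes with $\min_\square\chi_r\le n$, and it is zero on the others. The order complex of those cubes is $S_n^*$.

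So the dual of $E_2^{q,i}$ is $H_q(S_n^*;\mathbb Q)=H_q(S_n;\mathbb Q)$. Removing the Tate twist by $\nu+m+\gamma$ places it in weight $-2(p_g-n)$ and degree $2(p_g-n)+q$. ∎

## 7. Proofs of Theorems B and C

The maps in (9) restrict to equivalences on the $T$-fixed sets, which are $G$ or $G\times R$. Hence they are equivalences on the complements of the fixed sets. By the Gysin sequence, they induce isomorphisms on $H_c^*$ of the projectivizations.

### Proof of Theorem B

For a cube with vertices in $x+L$, let $w(\square)$ be the maximum of $w$ on its vertices. For a box put
$$\mathcal E[x_0,x_1]=\sum_{\square\subset[x_0,x_1]}(-1)^{\dim\square+1}w(\square).$$
We use two results of Némethi [N2, §2.3 and Theorems A, B].

- **(N1)** For every connected negative definite tree, $z(l')=\sum_{J\subset\mathcal V}(-1)^{|J|+1}w([l',l'+E_J])$.
- **(N2)** If a box in $x+L$ carries the lattice homology, then its $\mathcal E$ equals $-\mathfrak{sw}_x$.

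Take $r=x$, and compare the Euler characteristics of the projectivizations of the two ends of (9):
$$\gamma+\int_{P_x}h^1\,de=\sum_{\square\subset R}(-1)^{\dim\square}\min\nolimits_\square d.$$
Since $d(l)=\gamma+w(x)-w(x+l)$, this says
$$\int_{P_x}h^1\,de=w(x)+\mathcal E[x,x+Z].\tag{10}$$

Let $h=[x]$. Choose $x_0\in x+L$ with $x_0\le x$ and $x_0\le r_h$. Choose $x_1=x+Z$ far out along a ray in the interior of the Lipman cone. By Lemma 2 and (N2), $\mathcal E[x_0,x_1]=-\mathfrak{sw}_x$. In view of (10), it remains to prove
$$\mathcal E[x_0,x_1]-\mathcal E[x,x_1]=Q(x).$$

Group the cubes on the left by their lowest vertex $l'$, which satisfies $l'\not\ge x$. Let $I=\{v:l'_v<(x_1)_v\}$, a nonempty set. The contribution of $l'$ is
$$\sum_{J\subset I}(-1)^{|J|+1}w([l',l'+E_J]).$$
If $I$ is disconnected, this vanishes, because $w([l',l'+E_J])-w(l')$ is additive over the components of $I$.

If $I$ is connected, (N1) identifies the contribution with a coefficient of the series of the subgraph on $I$. That coefficient vanishes unless $(l',E_v)\le0$ for all $v\in I$, that is,
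$$\sum_{v'\text{ adjacent to }v}l'_{v'}\le|E_v^2|\,l'_v\qquad(v\in I).$$
We know that $l'\ge x_0$ and that $l'_v<x_v$ for some $v\in I$. So these inequalities bound the coordinates of $l'$ on $I$ and on its neighbours, independently of $x_1$.

For $x_1$ large, a nonzero contribution therefore has $I=\mathcal V$, and it equals $z(l')$. Every term of the finite sum $Q(x)$ occurs in this way. This proves the first formula. Formula (2) is the case $x=0$, since $Q(0)=0$ and $h^1(\mathcal O)=p_g$. ∎

### Proof of Theorem C

Take $r=0$, $\mathcal L_0=\mathcal O$ and $Z$ invariant. Take $\beta$ divisible by the order of $\tau$, and let the marked points be a union of generic orbits.

The stabilizer of a marked point fixes its curve pointwise. So we can choose coordinates in which it acts by $(u,t)\mapsto(u,\eta t)$, with $\eta$ a root of unity, and transport them along the orbit. Trivialize $\mathcal F$ by $du\wedge dt/u$. Then $\tau$ acts linearly on $G$, $A$ and $B$, and permutes the coordinates of $R$. The map $c$ and the first two maps of (9) commute with $\tau$.

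For an automorphism of finite order, the Lefschetz number on $H_c^*$ equals $e$ of the fixed set. So the fixed sets in the projectivizations of $\tilde W\times B^*$ and $G\times\mathcal N$ have equal Euler characteristic. We compute both.

*First space.* Over $g\in G^\tau$, the fibre is a projective space whose fixed set has $e=\gamma+h^1(\mathcal L_g)$. Since $X/\tau$ is rational or smooth, $H^1(\mathcal O_{\tilde X})^\tau=0$. Thus $\mathcal L_g=\mathcal O$ for all $g$ in the vector space $G^\tau$. The total is $\gamma+p_g$.

*Second space.* Over $\theta\in R^\tau$, the map $\tau$ acts trivially on $H^*(\mathbb PN_{[\theta]})=\mathbb Z[U]/U^{d([\theta])}$. So the fixed set of that fibre has $e=d([\theta])$. The total is
$$\sum_{n<\gamma}e\big((S_n^*)^\tau\big)=\sum_{n<\gamma}\Lambda_n .$$

For $n\ge\gamma$ we have $S_n^*=R$, so $\Lambda_n=1$. Equating the two totals gives the formula for $p_g$.

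The same computation for the identity map shows that $\int_{P_0}h^1\,de$ is given by that formula with $e(S_n)$ in place of $\Lambda_n$. By Theorem B, (1) therefore holds whenever $\tau$ acts trivially on all the groups $H_*(S_n)$.

Suppose $\tau$ fixes all vertices of valency at least $3$. If there are none, $X$ is a cyclic quotient singularity, $P_0$ is a point, and (2) gives (1). Otherwise, the reduction theorem of László and Némethi [LN] shows that projection to the coordinates of these vertices induces an isomorphism from the homology of $S_n$, taken in the first quadrant, to that of its image. This projection is $\tau$-invariant, so $\tau$ acts trivially on $H_*(S_n)$. ∎
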